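\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The non-diagonal solutions of Vinogradov's system and matchings of roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Vinogradov's system of degree $k$ in $k+1$ pairs of variables has
$O_k(X^{(4+o(1))\log k})$ non-diagonal solutions of size at most $X$. The best
previous exponent was of order $\sqrt k$. We prove similar bounds for the system
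of odd power sums and for Vinogradov's system with one equation removed.
\end{abstract}

\maketitle

\section{Introduction}

Vinogradov's system of degree $k$ consists of the equations
\[
x_1^j+\cdots+x_s^j=y_1^j+\cdots+y_s^j\qquad(1\le j\le k).
\]
A solution is called \emph{diagonal} if $x$ is a permutation of $y$. Let
$J_{s,k}(X)$ be the number of integer solutions with $1\le x_i,y_i\le X$, and let
$T_s(X)=s!X^s+O(X^{s-1})$ be the number of diagonal ones. The paucity problem
asks how small the difference of these two numbers is.

For $s\le k$, every solution is diagonal by Newton's identities. For general $s$,
the size of $J_{s,k}(X)$ is known up to a factor $X^\eps$ by the work of
Bourgain, Demeter and Guth \cite{BDG} and of Wooley \cite{Woo16,Woo19}. These
theorems do not separate the diagonal solutions from the others.

The first case in which non-diagonal solutions can occur is $s=k+1$. They are
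the ideal solutions of the Prouhet--Tarry--Escott problem, and they correspond to
pairs of polynomials
\[
F_x(t)=\prod_{i=1}^s(t-x_i),\qquad F_y(t)=\prod_{i=1}^s(t-y_i)
\]
whose difference is a nonzero constant. One such solution gives $\gg X^2$
solutions by translation and dilation. In the other direction, Vaughan and Wooley
\cite{VW97} proved in 1997 that
\[
J_{k+1,k}(X)-T_{k+1}(X)\ll X^{\sqrt{4k+5}+\eps}.
\]

Their method has been extended to two related systems. The first is
\begin{equation}\label{eq:odd}
z_1^{2j-1}+\cdots+z_{2k+2}^{2j-1}=0\qquad(1\le j\le k).
\end{equation}
Let $V_k(X)$ be the number of its integer solutions with $|z_i|\le X$, and let
$L_k(X)$ count those in which the variables split into $k+1$ pairs with sum zero.
Br\"udern and Robert \cite{BR} bounded $V_k(X)-L_k(X)$ with the exponent
$\frac67k+O(1)$, and Wooley \cite{Woo26} recently lowered this to
$\sqrt{8k+9}-1+\eps$. The second system is
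\begin{equation}\label{eq:slice}
x_1^j+\cdots+x_k^j=y_1^j+\cdots+y_k^j\qquad(1\le j\le k,\ j\ne k-d),
\end{equation}
where $0\le d<k$. Let $I_{k,d}(X)$ be the number of its integer solutions with
$1\le x_i,y_i\le X$. For $d<k/2$, Wooley \cite{Woo23} bounded
$I_{k,d}(X)-T_k(X)$. His exponent is at most $\sqrt{4k(d+1)+(d+1)^2}$ for
$1\le d\le k/4$, and it is smaller than $k$ for $1\le d\le(k-2)/4$.

None of these exponents is of order smaller than $\sqrt k$. The method fixes $r$
variables and then a product of common divisors of size about $X^{k/r}$, so that
the exponent is about $r+k/r$. Wooley \cite[Sec.~4]{Woo26} describes, as a
speculation, an enhancement that would give an exponent $O(k^{1/3})$ for
\eqref{eq:odd}, and leaves it open. In \cite[Sec.~5]{Woo23} he raises the problem
of larger $d$ in \eqref{eq:slice}, and explains why the method cannot pass
$d=k/2$.

In this paper we replace the square root by a logarithm. Put
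\[
\theta(s)=\inf_{\tau>1}\Bigl(1+\tau+\frac{4\log 4s}{1-\tau^{-1/2}}\Bigr).
\]
The choices $\tau=9$ and $\tau=(\log4s)^{2/3}$ give
\[
\theta(s)\le 10+6\log 4s,\qquad \theta(s)=4\log s+O\bigl((\log s)^{2/3}\bigr).
\]

\begin{maintheorem}\label{thm:main}
Let $k\ge2$ and $\eps>0$. For $X\ge1$ the following bounds hold, with constants
depending only on $k$ and $\eps$.
\begin{enumerate}
\item $J_{k+1,k}(X)-T_{k+1}(X)\ll X^{\theta(k+1)+\eps}$.
\item $V_k(X)-L_k(X)\ll X^{\theta(2k+2)+1+\eps}$.
\item $I_{k,d}(X)-T_k(X)\ll X^{\theta(k)+d+\eps}$ for every $0\le d<k$.
\end{enumerate}
\end{maintheorem}

Part (2) goes well past the exponent $O(k^{1/3})$. Part (3) is nontrivial as
soon as the missing degree $k-d$ exceeds $\theta(k)$, that is, for all but
$O(\log k)$ values of $d$. We have not optimized the constants: the exponent in
(1) is below $\sqrt{4k+5}$ for $k\ge900$, and for small $k$ the earlier bounds
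are better. We do not determine the true order of magnitude, nor whether the
exponents in (1) and (2) can be bounded independently of $k$.

In each of the three systems, the difference $F_x-F_y$ is divisible by an integer
$h$ which accounts for much of its size. Modulo a prime $p$ dividing $h$, the
roots of $F_x$ can be matched with those of $F_y$. To specify $p$ and the
matching costs a factor of about $p$, and it imposes $s$ linear congruences on
$(x,y)$. The main step is to show that on \emph{every} subspace $W$, the average
matching imposes almost $\frac12\dim W$ independent conditions, provided that
enough of $h$ is still unspecified. Hence a bounded power of $X$ pays for reducing
the dimension of the span of the solutions by a constant factor. About $\log s$
such reductions suffice.

The multiplicative identities from which we start are those of
\cite{VW97,BR,Woo23}, as is the use of the divisor bound at the end of the count.
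The matching of roots modulo a prime dividing the constant $F_x-F_y$ is
classical, see \cite{RS}. Confining points to a smaller variety by congruences is
the principle of the determinant method \cite{HB}. The loss of a constant
fraction of the dimension for each matching is reminiscent of the rank bounds for
two-query codes \cite{DS} and Sylvester--Gallai configurations \cite{BDWY}. No
result of these last four papers is used below.

\section{Congruent polynomials and their lattices}

\subsection{Notation}
We fix an integer $s\ge2$ and a real number $\tau>1$. For real numbers
$X,Y\ge1$, put
\[
R=\sqrt{2s}\,X,\qquad \nu=\frac{1-\tau^{-1/2}}2,\qquad A=\frac2\nu .
\]
Note that $R\ge2X\ge2$. Implied constants depend only on $s$, $\tau$ and $\eps$,
and a statement containing $\eps$ is asserted for every $\eps>0$. We write
$[s]=\{1,\ldots,s\}$. The letter $p$ denotes a prime, $v_p$ is the $p$-adic
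valuation, and $\omega(n)$ is the number of primes dividing $n$.

We use the standard facts that $(s!)^{\omega(n)}$ and the number of divisors of
$n$ are $\ll n^\eps$. We also use Rankin's bound
\begin{equation}\label{eq:rankin}
\#\{1\le a\le R:\ \text{every prime factor of $a$ divides $n$}\}
\le R^\eps\prod_{p\mid n}(1-p^{-\eps})^{-1}\ll(Rn)^\eps .
\end{equation}

\subsection{Congruent triples}
A \emph{congruent triple}, or simply a \emph{triple}, is a triple $(x,y,h)$ with
$x,y\in\Z^s\cap[-X,X]^s$ and $h$ a positive integer, such that
\[
F_x-F_y\in h\,\Z[t]
\qquad\text{and}\qquad
0<|F_x(y_j)|\le hY\quad\text{for all }j\in[s].
\]
For a triple we write $u_{ij}=x_i-y_j$. The definition implies that
\begin{equation}\label{eq:basic}
1\le|u_{ij}|\le R,\qquad h\mid F_x(y_j),\qquad h\mid F_y(x_i)
\qquad(i,j\in[s]).
\end{equation}
Moreover, $(x,y)$ is a nonzero vector of $\Z^{2s}$ of Euclidean length at most
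$R$.

Given a set $\T$ of triples, let $N(\T)$ be the number of distinct pairs $(y,h)$
that occur in it. Clearly $N(\T\cup\T')\le N(\T)+N(\T')$.

\subsection{Diagonal subspaces}
For a permutation $\pi\in S_s$, define
\[
U_\pi:\Q^{2s}\to\Q^s,\qquad U_\pi(x,y)=(x_i-y_{\pi(i)})_{i\in[s]},
\]
and let $B_\pi=\ker U_\pi$. For a nonzero subspace $W\subseteq\Q^{2s}$, put
\[
\kappa_\pi(W)=\dim U_\pi(W)=\dim W-\dim(W\cap B_\pi).
\]
We say that $\pi$ is \emph{transverse to $W$} if $\kappa_\pi(W)\ge\nu\dim W$. We
say that $\pi$ is a \emph{matching} of $(x,y)\in\Z^{2s}$ modulo $p$ if
$U_\pi(x,y)\equiv0\pmod p$.

\subsection{Short lattices}
By a \emph{lattice} we mean a nonzero subgroup $\Lambda$ of $\Z^{2s}$, of any
rank. Its determinant $\det\Lambda$ is its covolume in its real span. We have
$\det\Lambda\ge1$, since the square of $\det\Lambda$ is a Gram determinant of
integer vectors. Define
\[
\Psi(\Lambda)=2\rk\Lambda-\frac{\log\det\Lambda}{\log R}.
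\]

A lattice is \emph{short} if its vectors of length at most $R$ span
$\Lambda\otimes\Q$. For any lattice $\Lambda$, let $\Lambda^\flat$ be the
intersection of $\Lambda$ with the $\Q$-span of its vectors of length at most
$R$. Then $\Lambda^\flat$ is either zero or a short lattice. If $\Lambda$ is not
short, then $\rk\Lambda^\flat<\rk\Lambda$.

\begin{lemma}\label{lem:psi}
Let $\Lambda$ be a lattice of rank $\rho$.
\begin{enumerate}
\item If $\Lambda$ is short, then $1\le\rho\le\Psi(\Lambda)\le2\rho$.
\item If the vectors of $\Lambda$ of length at most $R^2$ span $\Lambda\otimes\Q$
and $\Lambda^\flat\ne0$, then $\Psi(\Lambda^\flat)\le\Psi(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Lambda$ is short, Hadamard's inequality gives $1\le\det\Lambda\le R^\rho$,
which is (1). For (2), let $\rho'=\rk\Lambda^\flat$. We can add $\rho-\rho'$
vectors of $\Lambda$ of length at most $R^2$ to a basis of $\Lambda^\flat$ so as
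to obtain a basis of a subgroup of finite index in $\Lambda$. Hence
$\det\Lambda\le R^{2(\rho-\rho')}\det\Lambda^\flat$, which is the claim.
\end{proof}

\section{Matchings modulo a prime}

We show that the primes dividing $h$ give matchings which are evenly spread over
the pairs $(i,j)$, and that such matchings cannot all fail to be transverse to a
subspace of large dimension.

\subsection{The matchings of a triple}

\begin{lemma}\label{lem:match}
Let $(x,y,h)$ be a triple and suppose that $p^v\mid h$, with $v\ge1$. Then there
are $\pi_1,\ldots,\pi_v\in S_s$ such that
\[
\#\{a:\pi_a(i)=j\}\le v_p(u_{ij})\qquad\text{for all }i,j\in[s].
\]
In particular, each $\pi_a$ is a matching of $(x,y)$ modulo $p$.
\end{lemma}

\begin{proof}
We first claim that for all $I,J\subseteq[s]$,
\begin{equation}\label{eq:hall}
\sum_{i\in I,\ j\in J}v_p(u_{ij})\ge v\,(|I|+|J|-s).
\end{equation}
We may assume that $r=|I|+|J|-s$ is positive. Put $f_I=\prod_{i\in I}(t-x_i)$
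and $g_J=\prod_{j\in J}(t-y_j)$, and let $\Z[t]_{<n}$ be the group of
polynomials of degree less than $n$. The Sylvester map
\[
\Z[t]_{<|J|}\oplus\Z[t]_{<|I|}\longrightarrow\Z[t]_{<|I|+|J|},
\qquad(f,g)\longmapsto ff_I-gg_J,
\]
has as its determinant the resultant $\pm\prod_{i\in I,\,j\in J}u_{ij}$. The
polynomials $f_{I^c}$ and $g_{J^c}$ have degrees $|J|-r$ and $|I|-r$. Thus the
vectors
\[
(t^bf_{I^c},\ t^bg_{J^c}),\qquad 0\le b<r,
\]
lie in the domain. Their first components are monic of distinct degrees, so these
vectors extend to a $\Z$-basis of the domain. Their images $t^b(F_x-F_y)$ are
divisible by $p^v$. Hence $p^{rv}$ divides the determinant, which proves
\eqref{eq:hall}.

Now consider the network with a source, $s$ left vertices, $s$ right vertices and
a sink. The arcs from the source to the left vertices and from the right vertices
to the sink have capacity $v$. The arc from the left vertex $i$ to the right
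vertex $j$ has capacity $v_p(u_{ij})$. A cut whose source side contains exactly
the left vertices in $I$ and the right vertices outside $J$ has capacity
\[
v(s-|I|)+v(s-|J|)+\sum_{i\in I,\ j\in J}v_p(u_{ij}),
\]
which is at least $vs$ by \eqref{eq:hall}. By the integral max-flow min-cut
theorem, there are integers $0\le n_{ij}\le v_p(u_{ij})$ with all row sums and all
column sums equal to $v$. By K\"onig's theorem, such a matrix is a sum of $v$
permutation matrices (see \cite{Sch} for both theorems).
\end{proof}

\subsection{The average codimension}

\begin{lemma}\label{lem:average}
Let $W\subseteq\Q^{2s}$ be a subspace of dimension $\rho\ge1$ and let $\mu>0$.
Let $w$ be a probability measure on $S_s$ such that
\[
M_{ij}:=w\{\pi:\pi(i)=j\}\le1/\mu\qquad\text{for all }i,j\in[s].
\]
Then
\[
\sum_{\pi\in S_s}w(\pi)\kappa_\pi(W)\ge
\frac12\Bigl(\rho-\sqrt{\rho s/\mu}\Bigr).
\]
\end{lemma}

\begin{proof}
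Extend scalars to $\R$. The orthogonal projections onto $W$ and onto $B_\pi$ have
the block forms
\[
P=\begin{pmatrix}P_1&Q\\Q^t&P_2\end{pmatrix},\qquad
E_\pi=\frac12\begin{pmatrix}1&C_\pi\\C_\pi^t&1\end{pmatrix},
\]
where $C_\pi$ is the permutation matrix with entries $1$ at the positions
$(i,\pi(i))$. Choose an orthonormal basis $b_1,\ldots,b_\rho$ of $W$ which
contains a basis of $W\cap B_\pi$. Then
\[
\dim(W\cap B_\pi)\le\sum_{a=1}^\rho\|E_\pi b_a\|^2=\tr(PE_\pi)
=\frac\rho2+\sum_{i=1}^sQ_{i,\pi(i)} .
\]
Averaging over $\pi$, we get
\[
\sum_\pi w(\pi)\kappa_\pi(W)\ge\frac\rho2-\sum_{i,j}M_{ij}Q_{ij}.
\]
Since $\sum_{i,j}M_{ij}=s$, we have $\sum_{i,j}M_{ij}^2\le s/\mu$. The identity
$P^2=P$ gives $QQ^t=P_1-P_1^2$. As $P_1$ is symmetric, the eigenvalues of $QQ^t$
are at most $1/4$. Also $\rk Q\le\rk P=\rho$. Therefore
$\sum_{i,j}Q_{ij}^2=\tr(QQ^t)\le\rho/4$, and the lemma follows from the
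Cauchy--Schwarz inequality.
\end{proof}

\begin{corollary}\label{cor:bad}
Let $W\subseteq\Q^{2s}$ be a subspace of dimension $\rho\ge1$, let $(x,y,h)$ be a
triple, and let $h_1$ be a positive divisor of $h$. Suppose that for every prime
$p\mid h_1$, no matching of $(x,y)$ modulo $p$ is transverse to $W$. Then
\[
h_1^{\rho/s}\le R^\tau .
\]
\end{corollary}

\begin{proof}
We may assume that $h_1>1$, and we write $h_1=R^\mu$. For each $p\mid h_1$, take
the permutations $\pi_{p,a}$, $1\le a\le v_p(h_1)$, given by
Lemma~\ref{lem:match}. Giving each pair $(p,a)$ the weight $\log p/\log h_1$
defines a probability measure $w$ on $S_s$. By Lemma~\ref{lem:match} and
\eqref{eq:basic},
\[
w\{\pi:\pi(i)=j\}\le\frac1{\log h_1}\sum_{p\mid h_1}v_p(u_{ij})\log p
\le\frac{\log|u_{ij}|}{\log h_1}\le\frac1\mu .
\]
No permutation in the support of $w$ is transverse to $W$. So
Lemma~\ref{lem:average} gives
\[
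\tfrac12(1-\tau^{-1/2})\rho=\nu\rho>\tfrac12\Bigl(\rho-\sqrt{\rho s/\mu}\Bigr).
\]
This is equivalent to $\mu\rho/s<\tau$.
\end{proof}

\subsection{Matchings and sublattices}
The rank of $U_\pi$ on a lattice may drop modulo $p$. For a short lattice, this
happens only for the prime factors of an integer of polynomial size.

\begin{lemma}\label{lem:delta}
There is a constant $c=c(s)$ with the following property. For every short lattice
$\Lambda$, with span $W$, there is an integer $1\le\Delta\le R^c$ such that for
all $p\nmid\Delta$ and all $\pi\in S_s$, the image of $U_\pi(\Lambda)$ in
$\F_p^s$ has dimension at least $\kappa_\pi(W)$.
\end{lemma}

\begin{proof}
Choose a basis $b_1,\ldots,b_\rho$ of $W$ consisting of vectors of $\Lambda$ of
length at most $R$. For each $\pi$, the matrix with columns $U_\pi b_a$ has rank
$\kappa_\pi(W)\le s$, and its entries are integers of absolute value at most
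$2R$. Choose a nonzero minor of size $\kappa_\pi(W)$, the empty minor being $1$.
Let $\Delta$ be the absolute value of the product of these $s!$ minors. Since
$R\ge2$, we have $\Delta\le R^c$ for a suitable $c=c(s)$.
\end{proof}

We fix such an integer $\Delta=\Delta(\Lambda)$ for each short lattice. A
\emph{pattern} for $\Lambda$ is a datum $\bq=(q,(\pi_p)_{p\mid q})$, where
$q\ge1$ is squarefree and coprime to $\Delta$, and each $\pi_p\in S_s$ is
transverse to the span of $\Lambda$. It defines the sublattice of finite index
\[
\Lambda[\bq]=\{z\in\Lambda:\ U_{\pi_p}z\equiv0\pmod p\ \text{ for all }p\mid q\}.
\]

\begin{corollary}\label{cor:index}
If $\bq$ is a pattern for a short lattice $\Lambda$ of rank $\rho$, then
\[
\Psi(\Lambda[\bq])\le\Psi(\Lambda)-\nu\rho\,\frac{\log q}{\log R}.
\]
\end{corollary}

\begin{proof}
Let $W$ be the span of $\Lambda$. For each $p\mid q$, the group
$\Lambda/\Lambda[\bq]$ maps onto the image of $U_{\pi_p}(\Lambda)$ in $\F_p^s$.
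By Lemma~\ref{lem:delta}, its order is divisible by $p^{\kappa_{\pi_p}(W)}$. The
primes are distinct, so this order is at least $q^{\nu\rho}$. Hence
$\det\Lambda[\bq]\ge q^{\nu\rho}\det\Lambda$.
\end{proof}

\section{The number of congruent triples}

Theorem~\ref{thm:main} will follow from a bound for all triples.

\begin{maintheorem}\label{thm:triples}
Let $s\ge2$ and $X,Y\ge1$. The number of pairs $(y,h)$ that occur in a congruent
triple is $O_{s,\eps}(X^{\theta(s)+\eps}Y)$.
\end{maintheorem}

The proof has three steps. We first show that the modulus of a pattern is bounded
in terms of the decrease of $\Psi$ that it causes. We then count the triples for
which no transverse matching is left. Finally, we combine the two estimates by
induction on the rank of a lattice containing $(x,y)$.

\subsection{The modulus of a pattern}
Call a pattern $\bq$ for $\Lambda$ \emph{admissible} if
$\Lambda[\bq]^\flat\ne0$ and the vectors of $\Lambda[\bq]$ of length at most
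$R^2$ span $\Lambda\otimes\Q$.

\begin{proposition}\label{prop:cost}
Let $\bq$ be an admissible pattern for a short lattice $\Lambda$, and put
$\Lambda'=\Lambda[\bq]^\flat$. Then
\[
q\le R^A\qquad\text{and}\qquad q\,R^{A\log\Psi(\Lambda')}\le R^{A\log\Psi(\Lambda)}.
\]
\end{proposition}

\begin{proof}
Write $q=R^\delta$, $\rho=\rk\Lambda$, $\Psi=\Psi(\Lambda)$ and
$\Psi'=\Psi(\Lambda')$. By Lemma~\ref{lem:psi}(2) and Corollary~\ref{cor:index},
we have $\Psi'\le\Psi-\nu\rho\delta$. By Lemma~\ref{lem:psi}(1), we have
$\rho\ge\Psi/2$ and $\Psi'\ge1$. Therefore
\[
\delta\le\frac2\nu\Bigl(1-\frac{\Psi'}\Psi\Bigr)
\le A\min\Bigl(1,\ \log\frac\Psi{\Psi'}\Bigr).\qedhere
\]
\end{proof}

\subsection{Triples without transverse matchings}
Let $W\subseteq\Q^{2s}$ be a nonzero subspace and let $n$ be a positive integer.
Denote by $\T(W,n)$ the set of triples with $(x,y)\in W$ which have the following
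property: if $p\mid h$ and $p\nmid n$, then no matching of $(x,y)$ modulo $p$ is
transverse to $W$.

\begin{proposition}\label{prop:finish}
Uniformly in $W$ and in $n\le R^{A+c}$, one has
\[
N(\T(W,n))\ll R^{1+\tau+\eps}\,Y .
\]
\end{proposition}

\begin{proof}
Let $\rho=\dim W$. The linear forms $y_1,\ldots,y_s$, restricted to $W$, span a
space of dimension at most $\min(\rho,s)$. Fix $J\subseteq[s]$ such that the
forms $y_j$, $j\in J$, are a basis of this space. For a point $(x,y)\in W$, the
coordinates $y_j$ with $j\in J$ then determine $y$.

Take $(x,y,h)\in\T(W,n)$. Let $h_1$ be the largest divisor of $h$ coprime to $n$.
By Corollary~\ref{cor:bad}, $h_1^{\rho/s}\le R^\tau$. Write
$|u_{ij}|=a_{ij}b_{ij}$, where $b_{ij}$ is the largest divisor of $u_{ij}$ coprime
to $n$. By \eqref{eq:basic} and the definition of a triple, the product
$\prod_i|u_{ij}|=|F_x(y_j)|$ is $h$ times a positive integer not exceeding $Y$.
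Taking the parts coprime to $n$, we obtain
\[
\prod_{i=1}^sb_{ij}\le h_1Y\qquad(j\in[s]).
\]
Multiply these inequalities over $j\in J$. Since $|J|\le\min(\rho,s)$, there is an
index $i\in[s]$ with
\begin{equation}\label{eq:row}
\prod_{j\in J}b_{ij}\le(h_1Y)^{|J|/s}\le R^\tau Y .
\end{equation}

We now count. There are $O(R)$ choices for $i$, for $x_i$ and for the signs of
the $u_{ij}$, $j\in J$. By \eqref{eq:rankin}, there are $O(R^\eps)$ choices for
the $a_{ij}$, $j\in J$. The number of tuples $(b_{ij})_{j\in J}$ of integers in
$[1,R]$ satisfying \eqref{eq:row} is at most $R^\tau Y(1+\log R)^s$, as one sees
by summing over all entries but one. These data determine $y_j=x_i-u_{ij}$ for
$j\in J$, and hence they determine $y$. Finally, $h$ divides the integer
$F_y(x_i)$, which is now known and satisfies $1\le|F_y(x_i)|\le R^s$. This leaves
$O(R^\eps)$ choices for $h$.
\end{proof}

\subsection{Induction on the rank}
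For a lattice $\Lambda$, let $\T(\Lambda)$ be the set of triples with
$(x,y)\in\Lambda$.

\begin{proposition}\label{prop:induction}
Uniformly for all short lattices $\Lambda$, one has
\[
N(\T(\Lambda))\ll R^{1+\tau+A\log\Psi(\Lambda)+\eps}\,Y .
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ have rank $\rho$ and span $W$, and put $\Delta=\Delta(\Lambda)$. We
assume the statement for all short lattices of rank less than $\rho$; for
$\rho=1$ this assumption is empty.

Take $(x,y,h)\in\T(\Lambda)$ and write $z=(x,y)$. Let $p_1<\cdots<p_r$ be the
primes which divide $h$, do not divide $\Delta$, and modulo which $z$ has a
matching transverse to $W$. Here $r=0$ is allowed. Choose one such matching for
each of these primes. Each $p_l$ divides some $u_{ij}$, so $p_l\le R$ by
\eqref{eq:basic}. For $0\le l\le r$, let $\bq_l$ be the pattern with modulus
$q_l=p_1\cdots p_l$ and with the chosen matchings, and put
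$\Lambda_l=\Lambda[\bq_l]$. Then $\Lambda_0=\Lambda$. The vector $z$ is nonzero,
has length at most $R$ and lies in every $\Lambda_l$. Hence it lies in every
$\Lambda_l^\flat$. There are two cases.

Suppose that some $\Lambda_l$ is not short, and take the least such $l$. Then
$l\ge1$, the lattice $\Lambda_{l-1}$ is short, and
$p_l\Lambda_{l-1}\subseteq\Lambda_l$. As $p_l\le R$, the pattern $\bq_l$ is
admissible. The triple lies in $\T(\Lambda_l^\flat)$, and
$\rk\Lambda_l^\flat<\rho$.

Suppose instead that every $\Lambda_l$ is short. Then $\bq_r$ is admissible. By
the choice of $p_1,\ldots,p_r$, the triple lies in $\T(W,q_r\Delta)$.

We have shown that $\T(\Lambda)$ is covered by the following sets, where $\bq$
runs over the admissible patterns for $\Lambda$ and
$\Lambda'=\Lambda[\bq]^\flat$:
\begin{enumerate}
\item[(a)] the set $\T(\Lambda')$, whenever $\rk\Lambda'<\rho$;
\item[(b)] the set $\T(W,q\Delta)$.
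\end{enumerate}
For a set of type (a) we apply the induction hypothesis. For a set of type (b) we
apply Proposition~\ref{prop:finish}, which is possible since
$q\Delta\le R^{A+c}$ by Proposition~\ref{prop:cost} and Lemma~\ref{lem:delta}. As
$\Psi(\Lambda')\ge1$, in both cases the number of pairs $(y,h)$ is
\[
\ll R^{1+\tau+A\log\Psi(\Lambda')+\eps}\,Y
\le q^{-1}R^{1+\tau+A\log\Psi(\Lambda)+\eps}\,Y,
\]
where the last inequality is Proposition~\ref{prop:cost}. There are at most
$(s!)^{\omega(q)}$ patterns with modulus $q$, and
\[
\sum_{q\le R^A}\frac{(s!)^{\omega(q)}}q\ll R^\eps .
\]
Summing over the admissible patterns proves the bound for $\Lambda$. The
induction has at most $2s$ steps, so the implied constant depends only on $s$,
$\tau$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triples}]
The lattice $\Z^{2s}$ is short and $\Psi(\Z^{2s})=4s$. By
Proposition~\ref{prop:induction}, the number of pairs is
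$\ll X^{1+\tau+A\log4s+\eps}Y$, where $A=4/(1-\tau^{-1/2})$. Choose $\tau$,
depending on $s$ and $\eps$, so that $1+\tau+A\log4s\le\theta(s)+\eps$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
We write $e_n$ for the elementary symmetric polynomials and $P_n$ for the power
sums. We use the identity of formal power series
\begin{equation}\label{eq:newton}
\sum_{n\ge0}(-1)^ne_n(x)t^n=\prod_i(1-x_it)
=\exp\Bigl(-\sum_{n\ge1}P_n(x)\frac{t^n}n\Bigr).
\end{equation}

\smallskip
(1) Let $s=k+1$ and let $(x,y)$ be a non-diagonal solution. By
\eqref{eq:newton}, $e_n(x)=e_n(y)$ for $n\le k$. So $F_x-F_y$ is a constant $C$,
and $C\ne0$. Since $F_x(y_j)=C$ for all $j$, the triple $(x,y,|C|)$ is a congruent
triple with $Y=1$. The pair $(y,|C|)$ leaves two possibilities for $F_x$, and
hence at most $2\cdot s!$ for $x$. The bound follows from
Theorem~\ref{thm:triples}.

\smallskip
(2) Let $z$ be a solution of \eqref{eq:odd} which is not counted by $L_k(X)$. By
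\eqref{eq:newton}, the polynomial $\prod_i(1+z_it)-\prod_i(1-z_it)$ is divisible
by $t^{2k+1}$. It is odd and has degree at most $2k+2$. Hence it equals
$Ct^{2k+1}$ with $C=2e_{2k+1}(z)$, and so
\[
F_{-z}(t)-F_z(t)=Ct .
\]
If $C=0$, then $-z$ is a permutation of $z$. The nonzero entries of $z$ then split
into pairs with sum zero, and the number of zero entries is even. This contradicts
the choice of $z$, so $C\ne0$.

If no $z_j$ vanishes, then $F_{-z}(z_j)=Cz_j\ne0$ for all $j$. Thus $(-z,z,|C|)$
is a congruent triple with $s=2k+2$ and $Y=X$. By Theorem~\ref{thm:triples},
there are $O(X^{\theta(2k+2)+1+\eps})$ such solutions. If some $z_j$ vanishes,
let $z'$ be obtained from $z$ by deleting it. Then $F_{-z'}-F_{z'}=C$, so
$(-z',z',|C|)$ is a congruent triple with $s=2k+1$ and $Y=1$. There are
$O(X^{\theta(2k+1)+\eps})$ such solutions, and $\theta(2k+1)\le\theta(2k+2)$.

\smallskip
(3) Let $s=k$ and $m=k-d$, and let $(x,y)$ be a non-diagonal solution of
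\eqref{eq:slice}. We use the following theorem of Steinig \cite{Ste}, as in
\cite[Sec.~2]{Woo23}: two $n$-tuples of positive real numbers which have equal
power sums for $n$ distinct positive exponents are permutations of each other. If
$x_i=y_j$ for some $i$ and $j$, we delete these two entries and apply the theorem
with $n=k-1$, to find that $(x,y)$ is diagonal. Hence $F_x(y_j)\ne0$ for all $j$.

Put $g=(P_m(y)-P_m(x))/m$, so that $|g|\ll X^m$. By \eqref{eq:newton},
\[
\prod_i(1-x_it)\equiv\exp(gt^m)\prod_i(1-y_it)\pmod{t^{k+1}} .
\]
Therefore $F_x(t)-F_y(t)=\sum_{n=m}^kc_nt^{k-n}$, where the integers $c_n$ are
given by
\begin{equation}\label{eq:cn}
c_n=\sum_{1\le l\le n/m}\frac{g^l}{l!}\,(-1)^{n-lm}e_{n-lm}(y).
\end{equation}
In particular $g=c_m$ is an integer, and $g\ne0$ because $F_x\ne F_y$. Let $h$ be
the greatest common divisor of the $c_n$. Then $h\mid g$. By \eqref{eq:cn}, $g$
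divides $k!\,c_n$ for every $n$, so $g\mid k!\,h$. Thus $|g|/h$ is a divisor of
$k!$.

It also follows from \eqref{eq:cn} that $|c_n|\ll|g|X^{n-m}\ll hX^{n-m}$. Hence
\[
0<|F_x(y_j)|=\Bigl|\sum_{n=m}^kc_ny_j^{k-n}\Bigr|\ll hX^d\qquad(j\in[k]).
\]
So $(x,y,h)$ is a congruent triple with $Y=KX^d$, for a constant $K\ge1$
depending only on $k$. The pair $(y,h)$ leaves $O(1)$ possibilities for $g$. By
\eqref{eq:cn}, $y$ and $g$ determine $F_x$, and hence they determine $x$ up to a
permutation. The bound follows from Theorem~\ref{thm:triples}. \qed

\begin{thebibliography}{BDWY13}

\bibitem[BDWY13]{BDWY}
B.~Barak, Z.~Dvir, A.~Wigderson, and A.~Yehudayoff,
\emph{Fractional Sylvester--Gallai theorems},
Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 19213--19219.

\bibitem[BDG16]{BDG}
J.~Bourgain, C.~Demeter, and L.~Guth,
\emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees
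higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem[BR12]{BR}
J.~Br\"udern and O.~Robert,
\emph{A paucity estimate related to Newton sums of odd degree},
Mathematika \textbf{58} (2012), 225--235.

\bibitem[DS07]{DS}
Z.~Dvir and A.~Shpilka,
\emph{Locally decodable codes with two queries and polynomial identity testing
for depth 3 circuits}, SIAM J. Comput. \textbf{36} (2007), 1404--1434.

\bibitem[HB02]{HB}
D.~R. Heath-Brown,
\emph{The density of rational points on curves and surfaces},
Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem[RS90]{RS}
E.~Rees and C.~Smyth,
\emph{On the constant in the Tarry--Escott problem},
Cinquante ans de polyn\^omes, Lecture Notes in Math., vol. 1415, Springer, 1990,
pp.~196--208.

\bibitem[Sch03]{Sch}
A.~Schrijver,
\emph{Combinatorial optimization: polyhedra and efficiency}, Springer, 2003.

\bibitem[Ste71]{Ste}
J.~Steinig,
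\emph{On some rules of Laguerre's, and systems of equal sums of like powers},
Rend. Mat. (6) \textbf{4} (1971), 629--644.

\bibitem[VW97]{VW97}
R.~C. Vaughan and T.~D. Wooley,
\emph{A special case of Vinogradov's mean value theorem},
Acta Arith. \textbf{79} (1997), 193--204.

\bibitem[Woo16]{Woo16}
T.~D. Wooley,
\emph{The cubic case of the main conjecture in Vinogradov's mean value theorem},
Adv. Math. \textbf{294} (2016), 532--561.

\bibitem[Woo19]{Woo19}
T.~D. Wooley,
\emph{Nested efficient congruencing and relatives of Vinogradov's mean value
theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem[Woo23]{Woo23}
T.~D. Wooley,
\emph{Paucity problems and some relatives of Vinogradov's mean value theorem},
Math. Proc. Cambridge Philos. Soc. \textbf{175} (2023), 327--343,
arXiv:2107.12238.

\bibitem[Woo26]{Woo26}
T.~D. Wooley,
\emph{Strong paucity in the Br\"udern--Robert Diophantine system},
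arXiv:2601.05121 (2026).

\end{thebibliography}

\end{document}
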